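\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\im}{Im}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Property (T) for non-orientable surfaces]{Property (T) for the mapping class groups of non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of a closed non-orientable surface of sufficiently large genus has Kazhdan's property (T). We restrict an affine action to the mapping class groups of orientable subsurfaces, where Hodge theory provides fixed points and estimates that are uniform in the genus. We then compare the fixed points coming from overlapping subsurfaces.
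\end{abstract}

\maketitle

\section{Introduction}

Let $N_g$ be the connected sum of $g$ projective planes, and let $N_g^1$ be obtained from it by removing an open disc. The mapping class group of a compact surface $X$ is
$$
\Mod(X):=\pi_0\,\mathrm{Diff}(X,\partial X),
$$
where diffeomorphisms preserve the orientation if $X$ is oriented. A finitely generated group has Kazhdan's property (T) if and only if each of its affine isometric actions on a real Hilbert space has a fixed point \cite{BHV}. The group $\Mod(N_3)\cong \mathrm{GL}_2(\mathbb Z)$ is virtually free, so it does not have this property. Our aim is to show that the opposite happens in large genus.

\begin{theorem}\label{thm:main}
There exists $g_0$ such that $\Mod(N_g)$ has property (T) for every $g\geq g_0$.
\end{theorem}

In particular, for $g\ge g_0$, every subgroup of finite index in $\Mod(N_g)$ has finite abelianization and fixes a point whenever it acts on a tree.

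The Teichm\"uller space of $N_g$ has real dimension $3g-6$ and carries no natural complex structure, so Hodge theory does not apply to it directly. We apply it instead to orientable subsurfaces, starting from the following result.

\begin{theorem}\label{thm:or}
Let $X$ be a compact oriented surface of genus $h\ge 13$ with $n$ boundary components, $1\le n\le 5$. Then $\Mod(X)$ has property (T).
\end{theorem}

Given an orthogonal representation $V$ of a group $H$, we write $P_H$ for the orthogonal projection onto the space $V^H$ of fixed vectors. For an affine action, this notation refers to the linear part. To pass from a subgroup to a larger group we use an elementary descent.

\begin{lemma}\label{lm:descent}
Let a group act by affine isometries on a Hilbert space. Let $K$ be a subgroup and $y$ an element with $y^{-1}\in KyK$. Suppose that, for some $0<\epsilon_0<1$, every point $o$ fixed by $K$ satisfies
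\begin{equation}\label{eq:descent}
|P_K(yo-o)|\geq \epsilon_0\,|yo-o|.
\end{equation}
Then every such $o$ lies within $\epsilon_0^{-2}|yo-o|$ of a point fixed by $K$ and $y$.
\end{lemma}

For odd genus we take for $K$ the stabilizer of a curve with orientable complement. Theorem \ref{thm:or} attaches a point of the Hilbert space to every such curve. If \eqref{eq:descent} fails, certain differences of these points are almost orthogonal. This is deduced in Sections \ref{sec:restr} and \ref{sec:fam} from the Hodge index theorem. Almost orthogonality forces a linear relation on each subsurface of genus two, and in Section \ref{sec:odd} we show that this relation is contradictory. Even genus is treated in Section \ref{sec:even}. The analytic input for Theorem \ref{thm:or} is proved in the Appendix.

Korkmaz \cite{Kor} showed that the abelianization of $\Mod(N_g)$ has order two for $g\ge7$, and Paris and Szepietowski \cite{PS} gave a finite presentation. We are not aware of an earlier proof of property (T), or of the finiteness of all virtual abelianizations, for any infinite group $\Mod(N_g)$. Property (T) is known for $\mathrm{Aut}(F_n)$, $n\ge 4$ \cite{KNO,KKN,Nit}, and for some quotients of orientable mapping class groups \cite{Now}.

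For closed orientable surfaces of genus at least five, property (T) has recently been announced by Yang, as reported in \cite{WS}. We do not use that result. We have not seen its proof, which may overlap with Section \ref{sec:or}, and we claim no priority in the orientable case. Both Yang's statement and Theorem \ref{thm:or} are incompatible with the announcement \cite{And}. Neither formally implies Theorem \ref{thm:main}. Indeed, $\Mod(N_g)$ has infinite index in the mapping class group of the orientation cover, and the groups of orientable subsurfaces have infinite index in $\Mod(N_g)$.

The use of holomorphic maps to Hilbert spaces goes back to Mok \cite{Mok} and to Korevaar and Schoen \cite{KS}. The first order obstruction in Lemma \ref{lm:neck} is of the kind used by Keel \cite{Keel} to show that the relative dualizing sheaf is not semiample in characteristic zero. Our averages over equilateral configurations are in the spirit of \.Zuk's criterion \cite{Zuk}.

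Throughout, curves, arcs and subsurfaces are taken up to isotopy, and the ends of an arc may slide along the boundary. We write $X-A$ for the complement of an open regular neighbourhood of $A$. For a subsurface $Y\subset X$ we let $\Mod(Y)$ act through its image in $\Mod(X)$, and we put $P_Y:=P_{\Mod(Y)}$. Standard facts on orientable mapping class groups can be found in \cite{FM}.

\section{Orientable surfaces with boundary}\label{sec:or}

In this section we prove Theorem \ref{thm:or}. Let $\Gamma$ be the pure mapping class group of a closed oriented surface of genus $h\ge13$ with $n$ punctures. Let $\T$ be its Teichm\"uller space and $\M_{h,n}=\T/\Gamma$. The group $\Mod(X)$ is a perfect central extension of $\Gamma$, so it suffices to prove property (T) for $\Gamma$ \cite[Theorem 1.7.11]{BHV}.

Suppose that it fails. By Proposition \ref{prop:hol}, $\Gamma$ acts on a complex Hilbert space $V$ by affine isometries $v\mapsto \gamma v+b(\gamma)$, and there is a non-constant equivariant holomorphic map
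$$
F:\T\longrightarrow V
$$
of finite energy for a metric of Poincar\'e type on $\M_{h,n}$. Cut the surface along a curve into a piece $S'$ of genus three without punctures and a piece $S$ of genus $h-3$.

\begin{lemma}\label{lm:neck}
The restriction of $b$ to the pure mapping class group $\Mod(S)$ is a pointwise limit of coboundaries.
\end{lemma}

\begin{proof}
Put $P=P_{S'}$. For finitely generated groups $G_1,G_2$, the reduced cohomology satisfies
$$
\overline H^1(G_1\times G_2,V)=\overline H^1(G_1,V^{G_2})\oplus \overline H^1(G_2,V^{G_1})
$$
by \cite[Theorem 3.1]{Sha}. Hence $(1-P)b$ is a limit of coboundaries on $\Mod(S)$. We show that $Pb$ is a coboundary there.

On $\Mod(S')$ the cocycle $Pb$ is a homomorphism, so it vanishes because this group is perfect. Thus $\Phi=PF$ is invariant under $\Mod(S')$, and in particular under the twist about $\partial S'$. Near the divisor where this curve is pinched, with local equation $q=0$, the map $\Phi$ is single valued, and $\partial\Phi/\partial q$ is square integrable for Lebesgue measure. Therefore $\Phi$ extends holomorphically to $q=0$. It is enough to prove that it is constant on this divisor, since its value is then fixed by the affine action of $\Mod(S)$ with cocycle $Pb$. Composing with a linear functional, we may take $\Phi$ to be scalar.

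Let $C$ be a marked curve of genus $h-3$ with $n$ punctures, with a further point $x$ and a local coordinate $z$ at $x$. Let $C'$ be an unmarked curve of genus three, with a point $x'$ and a local coordinate $z'$. Gluing by $zz'=q$ gives a curve whose marking is defined up to $\Mod(S')$. On these curves we can therefore expand
$$
\Phi=\Phi_0+q\,\Phi_1+q^2\Phi_2+\cdots .
$$
The coefficient $\Phi_0$ depends only on $(C,x)$, because holomorphic functions on $\M_{3,1}$ are constant. Replacing $z'$ by $cz'$ multiplies $\Phi_m$ by $c^{-m}$.

For $k\ge1$, let $L'_k$ denote the derivative when $z'$ is changed by the flow of $z'^{k+1}\partial_{z'}$. Let $L_{-k}$ denote the derivative along the deformation of $(C,x,z)$ in which the coordinate disc is cut out and glued back by the flow of $z^{1-k}\partial_z$. On the neck we have
$$
z'^{k+1}\partial_{z'}=-q^k z^{1-k}\partial_z .
$$
So, fixing the signs suitably, $L'_k\Phi=q^kL_{-k}\Phi$. Comparing coefficients gives
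\begin{equation}\label{eq:ward}
L'_k\Phi_m=L_{-k}\Phi_{m-k}\quad (k\le m).
\end{equation}
The same computation, for vector fields vanishing to order at least $m+2$, shows that $\Phi_m$ depends only on the $(m+1)$-jet of $z'$.

Fix $(C,x,z)$. By \eqref{eq:ward}, $L_1'\Phi_1$ is the constant $L_{-1}\Phi_0$. If this constant were non-zero, the equation $\Phi_1=0$ would select at each $x'\in C'$ a $2$-jet of coordinate, uniquely up to scaling. This amounts to a holomorphic connection on the canonical bundle of $C'$, which is impossible as this bundle has degree four. Hence $L_{-1}\Phi_0=0$ identically, that is, $\Phi_0$ does not depend on $x$.

It follows that $\Phi_1$ defines a holomorphic one-form on $C'$, and so does $\varphi=L_{-1}\Phi_1$. The derivative $\varphi'=d\varphi/dz'$ scales like $\Phi_2$ and is killed by $L_2'$, while $L'_1\varphi'$ is a fixed non-zero multiple of $\varphi$. Subtracting a multiple of $\varphi'$ from $\Phi_2$, we obtain a function $\Psi$ with
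$$
L_1'\Psi=0,\qquad L_2'\Psi=L_{-2}\Phi_0 .
$$
Suppose that $L_{-2}\Phi_0\neq0$. Then $\Psi=0$ selects at each point a $3$-jet of coordinate, uniquely up to M\"obius transformations. We get a projective connection on every curve of genus three, depending holomorphically on the curve and independent of any marking. Its difference with the Fuchsian connection is a smooth $(1,0)$-form $\vartheta$ on $\M_3$. By \cite{ZT}, $\bar\partial\vartheta$ is a non-zero constant multiple of the Weil--Petersson form. This contradicts Stokes' theorem on a complete curve in $\M_3$.

Thus $L_{-2}\Phi_0=0$ for all $x$. Up to a constant factor, this number is the value at $x$ of the quadratic differential $d\Phi_0$ on $C$. Hence $d\Phi_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:or}]
The pull-back by $F$ of the K\"ahler form of $V$ is a closed semipositive $(1,1)$-form $\eta$ of finite mass on $\M_{h,n}$. Its class in $H^2(\Gamma,\mathbb R)$ is a constant multiple of the class of the cocycle
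$$
(\gamma,\gamma')\longmapsto \im\langle b(\gamma),\gamma b(\gamma')\rangle .
$$
The value of this cocycle on a $2$-cycle is continuous in $b$ and is zero when $b$ is a coboundary. By Lemma \ref{lm:neck} it vanishes on $H_2(\Mod(S),\mathbb R)$. Since $S$ has genus at least ten, this group maps onto $H_2(\Gamma,\mathbb R)$ by Harer's stability theorem \cite{Har2}. Therefore $\eta$ is exact.

For almost every curve $C$ of genus $h$, the restriction of $\eta$ to the configuration space of $n$ points on $C$ has finite mass. By the Skoda--El Mir theorem it extends by zero to a closed positive current $\Theta$ on $C^n$. As $\eta$ is exact, the class of $\Theta$ is a combination $\sum_{k<l}a_{kl}[\Delta_{kl}]$ of the diagonals.

If $n\ge2$, let $a_{12}$ be the largest coefficient. Integrating $\Theta$ over the last $n-2$ factors against area forms of mass one gives a closed positive current on $C\times C$ with no mass on the diagonal. Its intersection number with the diagonal is therefore non-negative:
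$$
0\le (2-2h)a_{12}+\sum_{l>2}(a_{1l}+a_{2l})\le (2n-2-2h)\,a_{12}.
$$
So all the coefficients are non-positive. For every $n$ we conclude that $\Theta=0$.

Hence $F$ factors through the Teichm\"uller space of the closed surface, and $\eta$ comes from $\M_h$. It is exact there too, since $H^2(\M_h,\mathbb R)$ injects into $H^2(\M_{h,n},\mathbb R)$ \cite{Har1}. So $\eta$ vanishes on complete curves. The boundary of the Satake compactification has codimension two, so such curves pass through a general point of $\M_h$ in a general direction. Thus $F$ is constant, a contradiction.
\end{proof}

\section{Restriction to subsurfaces of bounded genus}\label{sec:restr}

Theorem \ref{thm:or} gives no control of the Kazhdan constants as the genus grows. In this section we show that, for vectors with a large stabilizer, projecting onto the invariants of a subsurface of bounded genus is almost the same as projecting onto the invariants of the whole surface. We need a form of the Hodge index theorem.

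\begin{lemma}\label{lm:index}
Let $U$ be a dense Zariski open subset of a smooth projective surface $\mathcal X$. Let $\mathbb V$ be a flat bundle of real Hilbert spaces on $U$ without non-zero flat sections. Let $\theta_i$ be finitely many smooth closed real $(1,1)$-forms on $\mathcal X$, and let $v_i$ be a flat section of $\mathbb V$ on the intersection of $U$ with a neighbourhood of the support of $\theta_i$. Then $\theta=\sum v_i\theta_i$ satisfies $\int_U\langle\theta\wedge\theta\rangle\le0$.
\end{lemma}

\begin{proof}
Give $U$ a complete K\"ahler metric of finite volume that dominates a metric on $\mathcal X$. The form $\theta$ is closed and square integrable. Hence it is the sum of a harmonic $(1,1)$-form $\theta_0$ and an $L^2$-limit of differentials of compactly supported forms. The latter term does not affect the integral. By the K\"ahler identities the trace of $\theta_0$ is a square integrable harmonic section. By completeness it is flat, and so it is zero. Thus $\theta_0$ is primitive and the integral equals $-\|\theta_0\|^2$.
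\end{proof}

Let $Y$ be a compact oriented surface of genus $g$, and let $\beta$ be an arc joining two different boundary components. In a representation of $\Mod(Y)$ in which the boundary twists act trivially, we may regard the boundary components as punctures $p_1,p_2,\dots$, with $\beta$ joining $p_1$ to $p_2$. For a subsurface $Y'$ containing $\beta$ and these two components, let $\pi(Y')$ be the group obtained by pushing $p_1$ along loops in $Y'$.

\begin{lemma}\label{lm:step}
In such a representation, let $s$ be a vector fixed by $\Mod(Y-\beta)$. Let $Z\subset Y-\beta$ be a subsurface cut off by a single curve. Then
$$
|P_{\pi(Y-Z)}s-P_{\pi(Y)}s|^2\le |s|^2/N
$$
in each of the following cases:
\begin{enumerate}
\item[(a)] $Z$ has genus $m$, $1\le m<g$, it contains no puncture, and $N=\lfloor g/m\rfloor\,\frac{2g+1}{2m+1}$;
\item[(b)] $Z$ is a disc with two punctures other than $p_1,p_2$, and $N=2g+1$.
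\end{enumerate}
\end{lemma}

\begin{proof}
Since $\pi(Y)$ is normal, we may assume that it has no non-zero fixed vector. Put $v=P_{\pi(Y-Z)}s$.

Consider the family of curves
$$
y^2=p(x)+t,
$$
where $p$ is a real polynomial of degree $2g+1$ and all the zeros of $p'$ are real and of even multiplicity. Then $p$ is injective on $\mathbb R$. In case (a) we take $\lfloor g/m\rfloor$ of these zeros to have multiplicity $2m$. We place $p_2$ at the point at infinity. We place $p_3,p_4,\dots$ over constant real values of $x$ at which $p'\ne0$. These values are distinct, except that in case (b) the two punctures of $Z$ are the two points over a single value $c$.

After a sufficiently ramified base change, of degree $d$, the punctures become sections and the pointed family has stable reduction. Let $\mathcal X$ be the minimal resolution of the stable model, and let $\sigma$ be the section $p_2$. The function $x^g/y$ is a local coordinate along $\sigma$ for finite $t$. Near $t=\infty$ it is $t^{-1/(4g+2)}$ times a local coordinate. Therefore
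$$
\sigma^2=-\frac d{4g+2}.
$$

In case (a), look at the fibres with a singularity $y^2=x^{2m+1}$, and let $t$ now denote a local parameter centred at such a fibre. Stable reduction replaces the singularity by a tail of genus $m$, attached at a node with smoothing parameter $t^{1/(4m+2)}$. In case (b), look at the fibre $t=-p(c)$. Here the two punctures move onto a rational tail, attached at a node with smoothing parameter $(t+p(c))^{1/2}$. In both cases let $e_i$ be the orders of these smoothing parameters at the corresponding points of the new base. Their sum is $\lfloor g/m\rfloor d/(4m+2)$ in case (a) and $d/2$ in case (b), so that
$$
\sum_i e_i=-N\sigma^2 .
$$
Let $D_i$ be the pull-back to $\mathcal X$ of $e_i$ times the component of the $i$-th of these fibres that meets $\sigma$. The $D_i$ are disjoint, $D_i^2=-e_i$ and $D_i\cdot\sigma=e_i$.

Let $U$ be the complement in $\mathcal X$ of the sections and the singular fibres. A point of $U$ specifies the position of $p_1$, so our representation gives a flat bundle on $U$ without non-zero flat sections. The monodromy near $\sigma$ preserves the short arc from $p_1$ to $p_2$. Thus $s$ defines a flat section there.

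Near $D_i$ the monodromy is generated by $\pi(Y-Z_i)$ and a power of the twist about $\partial Z_i$, where $Z_i$ is an image of $Z$ under $\Mod(Y-\beta)$. This twist fixes $s$ and commutes with $\pi(Y-Z_i)$. Hence $v_i=P_{\pi(Y-Z_i)}s$ defines a flat section near $D_i$, and $\langle s,v_i\rangle=|v_i|^2=|v|^2$.

Represent $\sigma$ and the $D_i$ by curvature forms supported in small neighbourhoods of these divisors. Lemma \ref{lm:index} gives
$$
0\ge |s|^2\sigma^2+\sum_i(2e_i-e_i)|v|^2=-\sigma^2\,(N|v|^2-|s|^2). \qedhere
$$
\end{proof}

For a compact oriented surface $X$ of genus $h$, we denote by $X_j$ any subsurface of genus $j$ that contains $\partial X$ and is cut off by a single curve.

\begin{proposition}\label{prop:sat}
For every $\epsilon>0$ there is $j_0$ with the following property. Let $X$ have genus $h>j\ge j_0$, and let $\beta\subset X_j$ be an arc joining two different components of $\partial X$. In any orthogonal representation of $\Mod(X)$, every vector $s$ fixed by $\Mod(X-\beta)$ satisfies
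$$
|P_{X_j}s-P_Xs|\le\epsilon\,|s-P_Xs| .
$$
\end{proposition}

\begin{proof}
We may assume that $P_Xs=0$. The boundary twists of $X$ are central and belong to $\Mod(X_j)$, so after projecting $s$ we may assume that they act trivially. By the Birman exact sequence, $\Mod(X)$ is then generated by its normal subgroup $\pi(X)$ and by $\Mod(X-\beta)$, modulo these twists. Hence $P_{\pi(X)}s=0$. It suffices to bound $|P_{\pi(X_j)}s|$ when $j=l_0^2$ is a large square.

We pass from $X$ to $X_j$ in stages indexed by $l=\lceil\sqrt h\,\rceil,\dots,l_0+1$. At stage $l$ we first remove a subsurface of type (a), lowering the genus from $\min(h,l^2)$ to $(l-1)^2$. Except at the first stage, we then remove a subsurface of type (b), which merges the new boundary component with the one left by the previous stage.

Lemma \ref{lm:step} applies to each removal, in the subspace fixed by the boundary twists of the current surface, which contains $s$. Since $m<2l$, we have $N\ge l^2/C$ in both cases, for an absolute constant $C$. The projections involved are nested, so their differences are orthogonal, and
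$$
|P_{\pi(X_j)}s|^2\le\sum_{l>l_0}\frac{2C}{l^2}|s|^2\le\frac{2C}{l_0}|s|^2 . \qedhere
$$
\end{proof}

\section{Vectors attached to arcs and curves}\label{sec:fam}

In this section $X$ is a compact oriented surface of genus $h$ with at most four boundary components. We write $o(1)$ for a quantity that tends to zero as $h\to\infty$, uniformly in the representation.

\begin{definition}
Two arcs joining the same pair of distinct boundary components, or two non-separating curves, are \emph{independent} if they are disjoint and their union does not separate $X$.
\end{definition}

Ordered independent pairs of arcs joining two given components form a single orbit. So do ordered independent pairs of oriented curves. An equivariant family of vectors therefore sends pairwise independent objects to the vertices of a regular simplex. We shall often use the following fact: if $2m$ points are at mutual distance $D$, then
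\begin{equation}\label{eq:simplex}
\text{the barycentres of two complementary sets of $m$ of them are $D/\sqrt m$ apart.}
\end{equation}

\begin{proposition}\label{prop:corr}
Let $(s_\beta)$ be a $\Mod(X)$-equivariant family of vectors of norm at most one. Suppose that it is indexed either
\begin{enumerate}
\item[(i)] by the arcs joining two given distinct boundary components, or
\item[(ii)] by the oriented non-separating curves.
\end{enumerate}
Put $\bar s=P_Xs_\beta$. Then for independent $\beta,\beta'$ we have
$$
\langle s_\beta-\bar s,\,s_{\beta'}-\bar s\rangle=o(1).
$$
In particular, the barycentre of $m$ pairwise independent members of the family is within $m^{-1/2}+o(1)$ of $\bar s$.
\end{proposition}

\begin{proof}
We may assume that $\bar s=0$. Let $\kappa$ be the inner product in question. Fix a small $\epsilon>0$, and fix $j\ge\max(13,\epsilon^{-2})$ as in Proposition \ref{prop:sat}.

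(i) Generate $\Mod(X_j)$ by the twists about the standard system of non-separating curves \cite[Section 4.4]{FM}. In this system, consecutive boundary components are joined by arcs that each cross a single curve once. Order the components so that the new boundary of $X_j$ lies between the two given ones. We obtain disjoint arcs $\gamma_1,\gamma_2$ from the given components to the new one, such that each generating curve meets $\gamma_1\cup\gamma_2$ at most once.

Join $\gamma_1$ and $\gamma_2$ along the new boundary to form an arc $\beta_0\subset X_j$. For $1\le i\le 2m\le h-j$, let $\beta_i$ run parallel to $\beta_{i-1}$, except that it also passes around one foot of a new handle outside $X_j$. These arcs are pairwise independent. Let $u$ be the barycentre of $s_{\beta_1},\dots,s_{\beta_m}$, and let $u'$ be that of the next $m$ vectors.

Let $t$ be a generating twist. If its curve misses $\gamma_1\cup\gamma_2$, then $tu=u$. Otherwise $t\beta_i$ crosses $\beta_l$ once. This crossing can be slid off the end of the arcs whenever $\beta_l$ lies on the side towards which the twist turns. So $t\beta_i$ and $\beta_l$ are disjoint for all $i<l$, or for all $i>l$. They are then independent, because they differ in the homology of the handles outside $X_j$. By \eqref{eq:simplex}, one of $|tu-u'|$ and $|tu'-u|$ is at most $2/\sqrt m$, and so is $|u-u'|$. Hence $|tu-u|\le4/\sqrt m$.

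Let $m\to\infty$ with $h$. Theorem \ref{thm:or}, applied to the fixed surface $X_j$, gives $u=P_{X_j}u+o(1)$. Therefore
$$
|\kappa|=|\langle u,s_{\beta_0}\rangle|\le|P_{X_j}s_{\beta_0}|+o(1)\le\epsilon+o(1).
$$

(ii) Let $D$ be the distance between independent members of the family. Define a new equivariant family by
$$
s'_b=P_{X-b}\,s_a,
$$
where $a$ is any curve that crosses $b$ once, positively. This is well defined because $\Mod(X-b)$ is transitive on such curves.

Take $Y=X_{j+1}$ containing $a$ and $b$, and let $u$ be the barycentre of the vectors of $j$ pairwise independent curves outside $Y$. The surface $Y$ contains $j$ pairwise independent curves that cross $b$ once, positively. Their vectors have the same image under $P_{Y-b}$, and this projection fixes $u$. By \eqref{eq:simplex},
$$
|P_{Y-b}s_a-u|\le\epsilon D .
$$
The curve $a$ gives an arc in $X-b$, and Proposition \ref{prop:sat} yields
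$$
|P_{Y-b}s_a-s'_b|\le\epsilon|s_a-s'_b|\le\epsilon\,(D+|u-s'_b|).
$$
Hence $|s'_b-u|\le3\epsilon D$ and $|s'_b-s_a|\le2D$. The same $Y$ and $u$ can be used for two independent curves $b$. So the new family has $D'\le6\epsilon D$.

Iterating, we obtain families that converge to a single invariant vector. This vector is zero, because all the families are killed by $P_X$. Summing the steps gives $|s'_b|=O(\epsilon)$. Thus $|u|=O(\epsilon)$ and $\kappa=\langle u,s_a\rangle=O(\epsilon)$.
\end{proof}

From now on $X$ has two boundary components, one of which is called $B$.

\begin{definition}
A \emph{tethered torus} is a pair $\alpha=(T,\tau)$, where $T\subset X$ is a one-holed torus and $\tau$ is an arc in $X-T$ from $B$ to $\partial T$.
\end{definition}

If $a\subset T$ is a non-separating curve, the one-holed tori containing $a$ correspond to the arcs in $X-a$ that join the two copies of $a$. So we can forget first the tether, then the torus, and finally the curve. This gives the next two lemmas.

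\begin{lemma}\label{lm:orth}
Let $(d_\alpha)$ be an equivariant family of unit vectors indexed by the tethered tori, and put $\bar d=P_Xd_\alpha$. Let $\alpha=(T,\tau)$. Let $Y\supset T$ be a connected subsurface of genus at least $h-2$ that meets $\tau$ in a single terminal segment. Then $P_Yd_\alpha=\bar d+o(1)$.
\end{lemma}

\begin{proof}
Averaging a vector over translates by $\Mod(Y)$ does not change its image under $P_Y$. The orbit of $\tau$ under $\Mod(Y-T)$ contains $m$ arcs that are pairwise independent in $X-T$, with $m\to\infty$. To get them, take parallel copies of the initial segment and let the terminal segments pass around different handles. By Proposition \ref{prop:corr}(i) we may replace $d_\alpha$ by $P_{X-T}d_\alpha$, with an error $o(1)$. In the same way, averaging over $\Mod(Y-a)$ replaces this vector by $P_{X-a}d_\alpha$. Finally, we average over pairwise independent curves in $Y$ and apply Proposition \ref{prop:corr}(ii).
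\end{proof}

\begin{lemma}\label{lm:sat2}
For every $\epsilon>0$ there is $j\ge13$ such that the following holds for all large $h$. If $\alpha\subset X_j$ is a tethered torus and $s$ is fixed by $\Mod(X-\alpha)$, then $|P_{X_j}s-P_Xs|\le\epsilon|s|$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:sat} to $s$ on $X-T$, and then to $P_{X-T}s$ on $X-a$. For large $j$ this shows that $P_{X_j}s$ is within $\epsilon|s|/2$ of $P_{X_j}P_{X-a}s$. The vector $P_{X-a}s$ belongs to an equivariant family indexed by the oriented non-separating curves. Average it over $j$ pairwise independent curves in $X_j$ and apply Proposition \ref{prop:corr}(ii).
\end{proof}

\section{Surfaces of odd genus}\label{sec:odd}

We first prove the descent lemma stated in the Introduction.

\begin{proof}[Proof of Lemma \ref{lm:descent}]
Put $d=yo-o$ and $\bar d=P_Kd$. Since $y^{-1}\in KyK$, the vector $-y^{-1}d=y^{-1}o-o$ also projects to $\bar d$. The point $o'=o+\bar d/2$ is fixed by $K$, and
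$$
|yo'-o'|^2=|d|^2-2|\bar d|^2+\tfrac14|y\bar d-\bar d|^2\le(1-\epsilon_0^2)|d|^2 .
$$
Iterating gives a convergent sequence of total length at most $\epsilon_0^{-2}|d|$.
\end{proof}

In the rest of this section we prove property (T) for $G=\Mod(N)$, where $N=N^1_{2h+1}$ and $h$ is large. The group $\Mod(N_{2h+1})$ is a quotient of $G$.

We use the following generators \cite{PS}. Represent $N^1_g$ as a disc with a row of $g$ crosscaps. Then $\Mod(N_g^1)$, and also $\Mod(N_g)$, is generated by
\begin{enumerate}
\item[(1)] the twists about the curves through two consecutive crosscaps,
\item[(2)] the twist about the curve through the first four crosscaps,
\item[(3)] the transposition of the first two crosscaps.
\end{enumerate}

\subsection{Characteristic curves}

Call a one-sided curve $\mu\subset N$ \emph{characteristic} if $X=N-\mu$ is orientable. Then $X$ has genus $h$ and two boundary components, namely $\partial N$ and a circle $B$ that doubly covers $\mu$. The group $G$ is transitive on characteristic curves, and the stabilizer $K$ of $\mu$ is the image of $\Mod(X)$.

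Let $\alpha$ be an arc from $B$ to itself that cuts off a piece of genus $k$ not containing $\partial N$. Sliding its ends to antipodal points, we obtain a closed curve $\mu_\alpha$ that crosses $\mu$ once. It is homologous to $\mu$ modulo two, so it is characteristic. We say that $\mu$ and $\mu_\alpha$ differ by a \emph{flip of genus $k$}. This relation is symmetric, and $G$ is transitive on the ordered pairs that satisfy it. For $k=1$, the arcs $\alpha$ are the same thing as tethered tori.

Two disjoint arcs $\alpha,\beta$ of this kind cut $X$ into three pieces. The curves $\mu,\mu_\alpha,\mu_\beta$ can be pictured as three lines in general position in the projective plane, with the three pieces inserted into three of the four triangles. Each pair of lines separates one piece from the other two. If $\alpha,\beta$ cut off genus $k,l$, it follows that $\mu_\alpha$ and $\mu_\beta$ differ by a flip of genus
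\begin{equation}\label{eq:flip}
|k-l|\ \text{ if the pieces are nested},\qquad k+l\ \text{ if they are disjoint}.
\end{equation}

Fix a tethered torus $\alpha$. A regular neighbourhood $W$ of the union of $\mu$, the tether and the torus is a copy of $N_3^1$. Choose $y\in\Mod(W)$ with $y\mu=\mu_\alpha$. By symmetry $y^{-1}\in KyK$.

\begin{lemma}\label{lm:gen}
The group $G$ is generated by $K$ and $y$.
\end{lemma}

\begin{proof}
Take for $\mu$ the curve through all the crosscaps. The generators (1) and (2) lie in $K$. The generator (3) is supported in a neighbourhood of the core of the first crosscap and the first curve in (1). Together with $\mu$, these two curves fill a $K$-translate of $W$.

So it suffices to join any two characteristic curves of $W$ by flips of genus one. Cap $W$ with a disc. The closed surface $N_3$ has a unique isotopy class of one-sided curves with orientable complement \cite{GM}. A generic isotopy between our two curves passes across the centre of the disc finitely many times, and each passage is a flip of genus one.
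\end{proof}

\subsection{Comparing the fixed points}

By Theorem \ref{thm:or}, $K$ has a fixed point in every affine isometric action of $G$ on a Hilbert space. In view of Lemmas \ref{lm:descent} and \ref{lm:gen}, the odd case of Theorem \ref{thm:main} follows from the next result.

\begin{proposition}\label{prop:odd}
There is $\epsilon_0>0$ such that, for all large $h$, inequality \eqref{eq:descent} holds for every affine isometric action of $G$ and every point $o$ fixed by $K$.
\end{proposition}

\begin{proof}
Attach to the curve $\gamma\mu$ the point $o_{\gamma\mu}=\gamma o$, and put $d_\alpha=o_{\mu_\alpha}-o$. Suppose that the statement is false. After rescaling we have a sequence of actions, with $h\to\infty$, such that
$$
|d_\alpha|=1,\qquad P_Xd_\alpha=o(1)
$$
for all tethered tori $\alpha$. We reach a contradiction in three steps.

\emph{Step 1: a linear relation.} Let the arc $\beta$ cut off a piece of genus two. Write this piece as a tether together with a subsurface $R$ with one boundary component. The group $\Mod(R)$ is generated by the twists about a chain $a_1,b_1,c,b_2,a_2$, in which $a_1,c,a_2$ bound a pair of pants. Let $T_i$ be a regular neighbourhood of $a_i\cup b_i$. Choose disjoint tethered tori $\alpha_i=(T_i,\tau_i)$ inside the piece, and put $d_i=d_{\alpha_i}$.

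Lemma \ref{lm:orth}, with $Y=X-\alpha_1$, gives
\begin{equation}\label{eq:perp}
\langle d_1,d_2\rangle=o(1).
\end{equation}
By \eqref{eq:flip}, the quadrilateral with vertices $0,d_1,d_\beta,d_2$ has four sides of length one, and both its diagonals have length $|d_1-d_2|$. Hence
$$
|d_1+d_2-d_\beta|^2=4-2|d_1-d_2|^2=4\langle d_1,d_2\rangle=o(1).
$$
As $\Mod(R)$ fixes $d_\beta$, we obtain
\begin{equation}\label{eq:rel}
d_1+d_2=fd_1+fd_2+o(1)\qquad\text{for all } f\in\Mod(R).
\end{equation}

\emph{Step 2: removing the tethers.} Put $w_i=P_{X-T_i}d_i$. Let $f$ push $T_2$ once around a loop parallel to $a_1$. The tether $f\tau_2$ can be drawn so that it goes around $a_1$ inside a regular neighbourhood of $\alpha_1$ and then runs directly to $T_2$. So Lemma \ref{lm:orth} applies again with $Y=X-\alpha_1$, and $\langle d_1,fd_2\rangle=o(1)$. Taking the inner product of \eqref{eq:rel} with $fd_2$ and using \eqref{eq:perp}, we find
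$$
\langle d_2,fd_2\rangle=1+o(1).
$$
On the other hand, $\tau_2$ and $f\tau_2$ are independent arcs in $X-T_2$. By Proposition \ref{prop:corr}(i), the same inner product equals $|w_2|^2+o(1)$. Since $|w_1|=|w_2|$, it follows that $d_i=w_i+o(1)$ for $i=1,2$.

\emph{Step 3: moving the torus.} Let $t_c$ be the twist about $c$. By \eqref{eq:rel} and Step 2,
\begin{equation}\label{eq:rel2}
(t_c-1)w_1=-(t_c-1)w_2+o(1).
\end{equation}
Let $Y_0$ be a regular neighbourhood of the union of $b_1$ and the pair of pants bounded by $a_1,c,a_2$. It is a two-holed torus that contains $T_1$ and $c$, and it has $a_2$ as a boundary component. Its complement is connected. The torus $T_2$ corresponds to the arc $b_2$ in $X-a_2$, and this arc meets $X-Y_0$ in a single terminal segment.

As in Lemma \ref{lm:orth}, we can choose $f_1,\dots,f_m\in\Mod(X-Y_0)$, with $m\to\infty$, that send this arc to pairwise independent arcs. They commute with $t_c$ and fix $w_1$. Apply them to \eqref{eq:rel2} and take the average. Proposition \ref{prop:corr}(i) on $X-a_2$ gives
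$$
(t_c-1)w_1=-(t_c-1)P_{X-a_2}w_2+o(1)=o(1),
$$
because $t_c\in\Mod(X-a_2)$.

The other four generators of $\Mod(R)$ fix $w_1$. A word of fixed length in the five generators takes $T_1$ to $T_2$, and so takes $w_1$ to $w_2$. Thus $d_1=d_2+o(1)$, which contradicts \eqref{eq:perp}.
\end{proof}

We record a consequence for later use. Let $V$ be an orthogonal representation of $G$, and consider the positive operator
$$
A=\tfrac14P_K(2+y+y^{-1})
$$
on $V^K$. For $s\in V^K$ orthogonal to $V^G$, Lemma \ref{lm:descent} gives $|ys-s|\ge\epsilon_0^2|s|$. Since $\langle As,s\rangle=|s|^2-\frac14|ys-s|^2$, we get
\begin{equation}\label{eq:gap}
|A^ks-P_Gs|\le(1-\epsilon_0^4/4)^k\,|s|\qquad(s\in V^K),
\end{equation}
with $\epsilon_0$ independent of $h$.

\section{Surfaces of even genus}\label{sec:even}

We now treat $\Mod(N_{2h+2})$, which is transitive on one-sided curves. Fix such a curve $\nu$. Its complement is the surface $N$ of Section \ref{sec:odd}. The stabilizer $L$ of $\nu$ contains the image of $G$ as a normal subgroup of index at most two. So $L$ has a fixed point in every affine isometric action.

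Call two one-sided curves \emph{adjacent} if they are disjoint and the complement of their union is non-orientable. The group $G$ is transitive on the curves adjacent to $\nu$. Let $\nu'=t\nu$ be one of them. Then $t^{-1}\in LtL$. Moreover $L$ and $t$ generate the whole group. Indeed, the cores of the standard crosscaps are pairwise adjacent, and each standard generator fixes one of them. By Lemma \ref{lm:descent}, the following result completes the proof of Theorem \ref{thm:main}.

\begin{proposition}
For all large $h$, every affine isometric action of $\Mod(N_{2h+2})$ and every point $o$ fixed by $L$ satisfy $|P_L(to-o)|\ge\frac14|to-o|$.
\end{proposition}

\begin{proof}
Attach the point $\gamma o$ to the curve $\gamma\nu$, put $d=to-o$, and rescale so that $|d|=1$. Adjacent curves then give points at distance one. The vector $P_Gd$ does not depend on the choice of $\nu'$, so it is fixed by $L$ and equals $P_Ld$.

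Choose $k$ with $(1-\epsilon_0^4/4)^k\le1/16$. Put $\epsilon=1/(16(k+1))$, and fix $j$ as in Lemma \ref{lm:sat2}. Let $Y\cong N^1_{2j+2}$ be a subsurface whose complement is orientable, of genus $h-j$. Arrange that $\nu$ and $\nu'$ are the cores of its second and third crosscaps. By the classification of surfaces, we can choose $\mu$ and $\alpha$ as in Section \ref{sec:odd} so that $\nu'\subset W\subset Y-\nu$. Then $Y-\nu-\mu$ is a subsurface $X_j$ of $X$. The group $\Mod(X-\alpha)$ fixes $d$ and commutes with $y$.

Join the first crosscap of $Y$ by a band to half of the handles outside $Y$. Join the last crosscap to the other half. We obtain two disjoint non-orientable subsurfaces $Z_1,Z_2$, which miss $\nu$ and $\nu'$. Each contains $m$ disjoint one-sided curves, with $m\to\infty$. These $2m$ curves, together with $\nu$ and $\nu'$, are pairwise adjacent. Let $u_1,u_2$ be the barycentres of the two corresponding sets of points, and put $\xi=u_1-o$. Then
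$$
|u_1-u_2|=o(1),\qquad|\xi|\le1,\qquad\langle\xi,d\rangle=\tfrac12 .
$$

Each standard generator of $\Mod(Y)$ is supported away from $Z_1$ or away from $Z_2$, so it moves $u_1$ by $o(1)$. The same is therefore true of each fixed element of $\Mod(Y)$. The element $y$ and the group $\Mod(X_j)$ also fix $o$. Using Theorem \ref{thm:or} for $X_j$, we get
$$
y^{\pm1}\xi=\xi+o(1),\qquad P_{X_j}\xi=\xi+o(1).
$$
By Lemma \ref{lm:sat2}, every vector $s$ of norm at most one that is fixed by $\Mod(X-\alpha)$ satisfies
$$
|\langle\xi,s-P_Ks\rangle|\le\epsilon+o(1).
$$
Apply this to $d$, and then to $\frac14(2+y+y^{-1})A^iP_Kd$ for $0\le i<k$. We obtain
$$
\langle\xi,A^kP_Kd\rangle\ge\tfrac12-(k+1)\epsilon-o(1).
$$
By \eqref{eq:gap}, $|P_Gd|\ge\frac12-\frac1{16}-\frac1{16}-o(1)$, which exceeds $\frac14$ for large $h$.
\end{proof}

\section{Outlook}

Our proof gives no value for $g_0$, because it uses the Kazhdan constants of finitely many groups from Theorem \ref{thm:or}, and these are obtained by contradiction. All the other estimates could be made explicit. The smallest possible $g_0$ remains unknown.

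We have also proved property (T) for $N_g^1$ when $g$ is large and odd. For more boundary components, one would have to control the flips that carry a boundary component across the characteristic curve.

\appendix
\section{Equivariant holomorphic maps}

We keep the notation of Section \ref{sec:or}. The boundary of $\overline\M_{h,n}$ has normal crossings in the orbifold sense. Hence $\M_{h,n}$ has a complete K\"ahler metric of finite volume and of Poincar\'e type: near the boundary it is comparable to a product of hyperbolic cusps and Euclidean discs. The following result adapts the compact case \cite{Mok,KS}.

\begin{proposition}\label{prop:hol}
If $\Gamma$ does not have property (T), then it has an affine isometric action on a complex Hilbert space $V$ that admits a non-constant equivariant holomorphic map $\T\to V$ of finite energy on $\M_{h,n}$.
\end{proposition}

\begin{proof}
By Shalom's theorem \cite[Theorem 6.1]{Sha}, there is a unitary representation with a cocycle $b$ that is not a limit of coboundaries.

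We first estimate $b$ on a Dehn twist $t$. The curve of $t$ bounds a subsurface of genus at least three, whose pure mapping class group $H$ is perfect and contains $t$ in its centre. Let $\rho$ be the spectral measure of the vector $b(t)$ for the operator $t$, with spectrum parametrized by $e^{i\lambda}$, $|\lambda|\le\pi$. For $\gamma\in H$ we have
\begin{equation}\label{eq:comm}
(\gamma-1)b(t)=(t-1)b(\gamma).
\end{equation}
So the $t$-invariant part $v$ of $b(t)$ is fixed by $H$. Then $\gamma\mapsto\langle b(\gamma),v\rangle$ is a homomorphism on $H$, and hence $v=0$.

Let $I$ be a compact subinterval of $(0,\pi/2]$ or of $[-\pi/2,0)$, and let $b_I$ be the corresponding spectral component of $b|_H$. By \eqref{eq:comm}, $b_I(\gamma)=\gamma\xi-\xi$, where $\xi=(t-1)^{-1}b_I(t)$. The function $\phi(\gamma)=\im\langle\gamma\xi,\xi\rangle$ satisfies
$$
\phi(\gamma^{-1})=-\phi(\gamma),\qquad
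|\phi(\gamma\gamma')-\phi(\gamma)-\phi(\gamma')|\le|b(\gamma)|\,|b(\gamma')| .
$$
Writing $t$ as a product of commutators in $H$, we see that
$$
\phi(t)=\int_I\frac{\sin\lambda}{|e^{i\lambda}-1|^2}\,d\rho(\lambda)
$$
is bounded independently of $I$. Hence $\int|\lambda|^{-1}d\rho<\infty$.

Put $\omega_t(r)=\max_{|k|\le r}|b(t^k)|$. Since $\omega_t(r)^2$ is at most a constant times $\int\min(r^2,\lambda^{-2})\,d\rho$, we get
\begin{equation}\label{eq:osc}
\int_1^\infty\omega_t(r)^2\,\frac{dr}{r^2}<\infty .
\end{equation}

We next construct an equivariant map of finite energy. A boundary chart lifts to a product of a polydisc and $k$ half-planes, with coordinates $x_l+ir_l$, $r_l\ge1$. Commuting twists $t_l$ act on it by $x_l\mapsto x_l+1$. Let $\ell:\mathbb R^k\to V$ be the multi-affine interpolation of the orbit of $0$ under these twists. For a bump function $\chi$ of integral one, put
$$
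f(x,r)=\int\ell(x_1+r_1s_1,\dots,x_k+r_ks_k)\,\chi(s_1)\cdots\chi(s_k)\,ds .
$$
The derivatives of $f$ in $x_l$ and $r_l$ are $O(\omega_{t_l}(r_l)/r_l)$. So $f$ has finite energy by \eqref{eq:osc}. Maps obtained in this way from overlapping charts differ by $O(1+\sum_l\omega_{t_l}(r_l))$, which is square integrable, again by \eqref{eq:osc}. Average over the finite isotropy groups, and patch with a smooth partition of unity on $\overline\M_{h,n}$. This gives an equivariant map $f:\T\to V$ of finite energy.

The closed square integrable form $df$ is the sum of a harmonic form and an $L^2$-limit of forms $du_i$, where the $u_i$ are compactly supported sections of the flat bundle with fibre $V$. The harmonic part is non-zero. Otherwise the equivariant maps $f-u_i$ would have energy tending to zero, and $b$ would be a limit of coboundaries.

The metric is complete and K\"ahler. So the $(1,0)$ and $(0,1)$ parts of a square integrable harmonic form are harmonic, and hence closed. Replacing $V$ by its conjugate if necessary, we obtain a non-zero closed holomorphic one-form that is square integrable. Its primitive on $\T$ is the required map. It is equivariant for an affine action with linear part $V$.
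\end{proof}

\begin{thebibliography}{99}

\bibitem{And} J.~E. Andersen, \emph{Mapping class groups do not have Kazhdan's property (T)}, arXiv:0706.2184.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{FM} B. Farb and D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{GM} F.~J. Gonz\'alez-Acu\~na and J.~M. M\'arquez-Bobadilla, \emph{On the homeotopy group of the non orientable surface of genus three}, Rev. Colombiana Mat. 40 (2006).

\bibitem{Har1} J. Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983).

\bibitem{Har2} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem{KKN} M. Kaluba, D. Kielak and P.~W. Nowak, \emph{On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$}, Ann. of Math. 193 (2021).

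\bibitem{KNO} M. Kaluba, P.~W. Nowak and N. Ozawa, \emph{$\mathrm{Aut}(\mathbb F_5)$ has property (T)}, Math. Ann. 375 (2019).

\bibitem{Keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem{KS} N. Korevaar and R. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem{Kor} M. Korkmaz, \emph{First homology group of mapping class groups of nonorientable surfaces}, Math. Proc. Cambridge Philos. Soc. 123 (1998).

\bibitem{Mok} N. Mok, \emph{Harmonic forms with values in locally constant Hilbert bundles}, J. Fourier Anal. Appl., special issue (1995).

\bibitem{Nit} M. Nitsche, \emph{Computer proofs for property (T), and SDP duality}, arXiv:2009.05134.

\bibitem{Now} P.~W. Nowak, \emph{Property (T) and nonlinearity of mapping class group quotients}, arXiv:2609.12196.

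\bibitem{PS} L. Paris and B. Szepietowski, \emph{A presentation for the mapping class group of a nonorientable surface}, Bull. Soc. Math. France 143 (2015).

\bibitem{Sha} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem{WS} \emph{$W^*$-superrigidity of mapping class groups of closed surfaces and central quotients of braid groups}, arXiv:2612.44444.

\bibitem{ZT} P.~G. Zograf and L.~A. Takhtadzhyan, \emph{On uniformization of Riemann surfaces and the Weil--Petersson metric on Teichm\"uller and Schottky spaces}, Math. USSR Sb. 60 (1988).

\bibitem{Zuk} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
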